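\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ht}{\widetilde{\mathcal{H}}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Xb}{\mathbb{X}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\Bo}{\mathfrak{B}}
\newcommand{\ez}{\mathbf{e}_3}
\newcommand{\Ut}{\widetilde{U}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\ddt}{\frac{d}{dt}}
\newcommand{\pf}{\noindent\textbf{Proof: }}
\newcommand{\qed}{\ \ $\square$\medskip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
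\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title{A Linearization Principle for Weak Solutions of a Compressible Flow-Structure PDE Model with Arbitrary Ambient Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the three dimensional compressible Navier-Stokes equations in a moving domain, part of whose boundary is an undamped elastic plate, near a smooth steady ambient flow of arbitrary size. We prove that the complete linearization about this flow generates a quasi-compact semigroup on the energy space, and that finitely many eigenvalues decide nonlinear stability among finite energy weak solutions. If all eigenvalues lie in the open left half plane, every weak solution of the same mass which starts close in energy stays close, and it converges exponentially if it satisfies the strong energy inequality. Vacuum and unbounded densities are allowed. If one eigenvalue lies in the open right half plane, the flow is nonlinearly unstable. The result appears to be new even when all walls are rigid. The proof rests on an estimate modulo compact terms, in which an entropy for the density, combined with the effective viscous flux, supplies as much interior damping as the ambient flow requires.
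\end{abstract}

\section{Introduction}

\subsection{Description of the problem}

Avalos and Geredeli \cite{AG} proved exponential stability for a linear model of a viscous gas which flows along an elastic plate. Their model is obtained by linearizing about a solenoidal ambient field $U$ and deleting lower order terms, and what remains is dissipative. The deleted terms are those through which an ambient flow feeds energy to a disturbance. Behind such models stands a harder question: is a given ambient flow stable for the \emph{nonlinear free boundary} problem, and can this be read off from the eigenvalues of the \emph{complete} linearization? A positive answer is taken for granted in flutter analysis and in the stability theory of compressible flows. Here we prove it, with no restriction on the Mach or Reynolds number.

\subsection{The PDE Model}

Write $x=(x',x_3)$. Let $\Xb$ be $\mathbb{R}^3$, or its quotient by periods in $x_1$ or in both $x_1$ and $x_2$, so that periodic ducts and channels are included. In the steady state the gas fills a bounded Lipschitz domain $\Oc\subset\Xb$. The plate is $\Gamma=\{(x',h(x')):x'\in\Omega\}$, where $h$ is a $C^2$ function of the horizontal variables and $\Omega$ is a bounded Lipschitz domain. We allow $\Omega$ to be the whole torus, in which case $H^2_0(\Omega)=H^2(\Omega)$. The rigid wall is $S=\partial\Oc\setminus\Gamma$. For some $a>0$, one of the following is assumed:
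\begin{enumerate}
\item[\textsf{(G.0)}] $\Omega=\emptyset$, so that all walls are rigid;
\item[\textsf{(G.1)}] $\Oc=\{x'\in\Omega,\ 0<x_3<h(x')\}$, with $h>2a$;
\item[\textsf{(G.2)}] the plate is a panel in a larger wall: within the set $\{\dist(x',\Omega)<a,\ |x_3-h(x')|<2a\}$, the domain $\Oc$ is given by $x_3<h(x')$.
\end{enumerate}
Let $w$ be the vertical displacement of the plate from its steady position, extended by zero. For $|w|<a$, the domain $\Oc_w$ is obtained from $\Oc$ by replacing $\Gamma$ with the graph of $h+w$. Put $n_w=(-\nabla(h+w),1)$. The density $\rho$, the velocity $u$ and the displacement $w$ solve
\begin{equation}\label{sys}
\left\{
\begin{array}{l}
\rho_t+\dv(\rho u)=0\ \text{ in }\Oc_w,\\
(\rho u)_t+\dv(\rho u\otimes u)-\dv\Sb(\nabla u)+\nabla p(\rho)=\rho f\ \text{ in }\Oc_w,\\
u=0\ \text{ on }S,\qquad u(x',h+w)=w_t\ez\ \text{ on }\Omega,\\
w_{tt}+\Delta^2w=g-\ez\cdot[\Sb(\nabla u)-p(\rho)I]\,n_w\ \text{ on }\Omega,\\
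w=0,\ \nabla w=0\ \text{ on }\partial\Omega .
\end{array}\right.
\end{equation}
Here $\Sb(\nabla u)=\nu\nabla u+(\nu+\lambda)(\dv u)I$, with $\nu>0$ and $\nu+\lambda\ge0$, and we put $\mu=2\nu+\lambda$. Since $u$ is vertical on the plate, $\Sb$ gives the same equations as the symmetric stress tensor. The pressure is $p(\rho)=\rho^\gamma$, where
\begin{equation}\label{gamma}
\gamma>12/7,\qquad\text{or }\gamma>3/2\text{ in class \textsf{(G.0)}}.
\end{equation}
The force $f$ and the load $g$ do not depend on time; $g$ includes the elastic force of the steady deflection. There is no drag and no structural damping.

An \emph{ambient state} is a steady solution $[\rho,u,w]=[r,U,0]$. Thus, with $\Sigma=\Sb(\nabla U)-p(r)I$,
\begin{equation}\label{steady}
\begin{array}{l}
\dv(rU)=0,\qquad rU\cdot\nabla U-\dv\Sigma=rf\ \text{ in }\Oc,\\
U=0\ \text{ on }\partial\Oc,\qquad g=\ez\cdot\Sigma n_0\ \text{ on }\Gamma .
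\end{array}
\end{equation}
We require that $r$, $U$, $f$ be given on $\Xb$ and bounded in $C^2$, $C^3$, $C^1$ respectively, and that $\inf r>0$. \emph{No smallness is assumed, and $U$ need not be solenoidal.} One example is Poiseuille flow, at any speed, past a flat panel in a smooth periodic duct.

\subsection{Notation}

We write $\|\cdot\|_s$ for $L^s$ norms. An unmarked integral is taken over the current fluid domain, and $\langle\cdot\rangle$ is the average over $\Oc$. The notation $A\lesssim B$ means $A\le CB$, where $C$ may depend on the ambient state but not on the solution or on time. We put
\[
P(\rho)=\frac{\rho^\gamma}{\gamma-1},\qquad H=P(\rho)-P(r)-P'(r)(\rho-r),\qquad G=r^{-1}\dv\Sigma .
\]
Fix $\eta\in C_c^\infty(-2a,2a)$ equal to $1$ on $[-a,a]$. For $\psi$ defined on $\Omega$, let $\psi_\ext=\psi(x')\eta(x_3-h(x'))\ez$.

\section{Preliminaries}

\subsection{Weak Solutions}

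A \emph{weak solution} on $[0,T)$ is a triple $[\rho,u,w]$, with $\rho\ge0$ and $|w|<a$, which has the following properties. Fluid quantities are extended by zero outside $\Oc_w$.
\begin{enumerate}
\item[(W.i)] $\rho$, $\rho u$, $w$, $w_t$ are weakly continuous in $L^\gamma$, $L^{2\gamma/(\gamma+1)}$, $H^2_0(\Omega)$, $L^2(\Omega)$ respectively. Moreover $\|u\|_{H^1(\Oc_w)}\in L^2_{loc}[0,T)$, and the boundary conditions for $u$ hold in the sense of traces.
\item[(W.ii)] In $\mathcal{D}'((0,T)\times\Xb)$ one has
\[
B(\rho)_t+\dv(B(\rho)u)+(\rho B'(\rho)-B(\rho))\dv u=0,
\]
for $B(z)=z$, and for all $B\in C^1$ which vanish at $0$ and are eventually constant.
\item[(W.iii)] If $\psi$ and $\phi-\psi_\ext$ are smooth and vanish near $\partial\Omega$ and $\partial\Oc_w$ respectively, then in $\mathcal{D}'(0,T)$
\begin{align*}
\ddt\Big[\int\rho u\cdot\phi+\int_\Omega w_t\psi\Big]={}&\int\rho u\cdot(\phi_t+u\cdot\nabla\phi)-\int\Sb(\nabla u):\nabla\phi\\
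&+\int\big(p(\rho)\dv\phi+\rho f\cdot\phi\big)+\int_\Omega(w_t\psi_t-\Delta w\Delta\psi+g\psi).
\end{align*}
\item[(W.iv)] Let $E=\int(\frac12\rho|u|^2+P(\rho))+\frac12\int_\Omega(w_t^2+|\Delta w|^2)$. Call $t_0$ a \emph{starting time} if $E(t_0)<\infty$ and, for all $t\ge t_0$,
\[
\df(t)\equiv E(t_0)-E(t)+\int_{t_0}^t\Big[\int\rho f\cdot u+\int_\Omega gw_t-\int\Sb(\nabla u):\nabla u\Big]\ge0 .
\]
Then $0$ is a starting time.
\end{enumerate}
The solution satisfies the \emph{strong energy inequality} if almost every $t_0$ is also a starting time. This is the usual energy inequality in differential form. The distance to the ambient state is measured by
\begin{equation}\label{dist}
\Ec=\int\Big(\frac12\rho|u-U|^2+H\Big)+\frac12\int_\Omega\big(w_t^2+|\Delta w|^2+w^2\big).
\end{equation}
By (W.i), $\Ec-E$ is continuous in time. Hence so is $\Ec+\df$.

\subsection{A Change of Variables}

Let $d=|x_3-h(x')|$. Let $j$ be a radial mollifier supported in the unit disc, and $j_d=d^{-2}j(\cdot/d)$. Let $\theta$ be a smooth cutoff which equals $1$ near $0$ and vanishes for $d\ge a/2$. For $w\in H^2_0(\Omega)$ set
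\[
Z(x)=\theta(d)\,(j_d*w)(x'),\qquad \Psi(x)=x+Z(x)\ez .
\]
Then, for $1\le s\le\infty$,
\begin{equation}\label{Z}
\begin{array}{c}
\big\||Z|+d|\nabla Z|\big\|_s\lesssim\|w\|_s,\qquad \big\||\nabla Z|+d|\nabla^2Z|\big\|_s\lesssim\|w\|_{W^{1,s}},\\[4pt]
|\partial_3Z|+d^{1/2}|\nabla Z|+d|\nabla^2Z|\lesssim\|w\|_{H^2}.
\end{array}
\end{equation}
Indeed, for $l\le i\le2$, a derivative of order $i$ of $j_d*w$ in $(x',d)$ is a sum of terms $d^{l-i}k_d*\partial^lw$ with $k\in C_c^\infty$. Young's inequality and $H^2\subset W^{1,4}$ then give every bound but the one for $\partial_3Z$. For that one, write $x'j(x')=\nabla\tilde{\jmath}$ with $\tilde{\jmath}\in C_c^\infty$. Then $\partial_d(j_d*w)=-d\,\tilde{\jmath}_d*\Delta w$, and $\|d\,\tilde{\jmath}_d\|_2\lesssim1$.

Consequently, if $\|w\|_{H^2}$ is small, $\Psi$ is a homeomorphism of $\Xb$ which maps $\Oc$ onto $\Oc_w$. It need not be Lipschitz.

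\subsection{The Linearized Flow-Structure Generator}

Put $k(w)=g-\ez\cdot\Sigma(x',h+w)n_w$. By (\ref{steady}), $k(0)=0$. The linear part of $k$ is the first order operator $k'w=\ez\cdot\Sigma\,(\nabla w,0)-w\,\ez\cdot(\partial_3\Sigma)n_0$. With $\sigma$ and $V$ standing for $\rho-r$ and $u-U$, the linearization of (\ref{sys}) is
\begin{equation}\label{lin}
\left\{
\begin{array}{l}
\sigma_t+\dv(\sigma U+rV)=0\ \text{ in }\Oc,\\
r(V_t+U\cdot\nabla V+V\cdot\nabla U)+\sigma G-\dv\Sb(\nabla V)+\nabla(p'(r)\sigma)=0\ \text{ in }\Oc,\\
V=0\ \text{ on }S,\qquad V=w_t\ez-w\,\partial_3U\ \text{ on }\Gamma,\\
w_{tt}+\Delta^2w=k'w-\ez\cdot[\Sb(\nabla V)-p'(r)\sigma I]\,n_0\ \text{ on }\Omega,
\end{array}\right.
\end{equation}
with $w$ clamped. To simplify the boundary condition, put $m=rU$ and
\[
\Lambda w=r^{-1}\big[(m\cdot\nabla Z)\ez-\partial_3(Zm)\big],\qquad v=V-\Lambda w .
\]
Then $\dv(r\Lambda w)=0$, $\Lambda w=-w\,\partial_3U$ on $\Gamma$, and $\Lambda w=0$ on $S$. Since $|m|\lesssim d$ on the support of $Z$ in $\Oc$, (\ref{Z}) shows that $\Lambda$ is bounded from $L^2$ to $L^2$ and from $H^1_0$ to $H^1$.

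The state is $y=[\sigma,v,w,\xi]$, where $\xi=w_t$. Let $\Ht=L^2(\Oc)\times L^2(\Oc)^3\times H^2_0(\Omega)\times L^2(\Omega)$, with
\begin{align*}
\|y\|^2&=\int_\Oc\Big(\frac{p'(r)}{r}\sigma^2+r|v|^2\Big)+\int_\Omega(\xi^2+|\Delta w|^2+w^2),\\
|y|_-^2&=\|\sigma\|_{H^{-1}(\Oc)}^2+\|v\|_2^2+\|w\|_2^2 .
\end{align*}
The perturbations which preserve mass form the subspace
\[
\Hc=\Big\{y\in\Ht:\ \int_\Oc\sigma+\int_\Omega r(x',h)\,w=0\Big\}.
\]
Let $\mathcal{V}$ consist of the pairs $[\phi,\psi]\in H^1(\Oc)^3\times H^2_0(\Omega)$ with $\phi-\psi_\ext\in H^1_0(\Oc)^3$. With $V=v+\Lambda w$, put
\begin{align*}
\mathfrak{a}(y;\phi,\psi)={}&-\int_\Oc\Sb(\nabla V):\nabla\phi+\int_\Oc p'(r)\sigma\dv\phi+\int_\Omega\big((k'w)\psi-\Delta w\Delta\psi\big)\\
&-\int_\Oc\big[r(\Lambda\xi+U\cdot\nabla V+V\cdot\nabla U)+\sigma G\big]\cdot\phi .
\end{align*}
The weak form of (\ref{lin}) is
\begin{equation}\label{linw}
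\sigma_t=-\dv(\sigma U+rv),\qquad w_t=\xi,\qquad \ddt\Big[\int_\Oc rv\cdot\phi+\int_\Omega\xi\psi\Big]=\mathfrak{a}(y;\phi,\psi)
\end{equation}
for all $[\phi,\psi]\in\mathcal{V}$. We write it as $y_t=\Ac y$. The domain $D(\Ac)$ consists of those $y\in\Hc$ with $[v,\xi]\in\mathcal{V}$ for which (\ref{linw}) defines an element $y_t$ of $\Hc$. The eigenvalues of the complexified operator $\Ac$ are thus the exponents of the finite energy, mass preserving normal modes of (\ref{lin}).

\section{Statement of Main Result and Literature}

\subsection{The Main Result}

\begin{theorem}\label{main}
Let the geometry be of class \textsf{(G.0)}, \textsf{(G.1)} or \textsf{(G.2)}, let (\ref{gamma}) hold, and let $[r,U,0]$ be any ambient state.

(a) $\Ac$ generates a $C_0$-semigroup on $\Hc$. For some $c>0$, its spectrum in $\{\Real\zeta\ge-c\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. If none has $\Real\zeta\ge0$, then $e^{\Ac t}$ decays exponentially.

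(b) Suppose that $\Ac$ has no eigenvalue with $\Real\zeta\ge0$. Then there are $\varepsilon,\beta,M>0$ such that every weak solution on $[0,T)$, $T\le\infty$, with $\int\rho(0)=\int_\Oc r$ and $\Ec(0)\le\varepsilon$, satisfies $|w|\le a/2$ and
\begin{equation}\label{stab}
\sup_{0\le t<T}\Ec(t)+\int_0^T\big(\Ec+\|\nabla(u-U)\|_{L^2(\Oc_w)}^2\big)\,dt\le M\Ec(0).
\end{equation}
If the solution satisfies the strong energy inequality, then
\begin{equation}\label{decay}
\Ec(t)\le Me^{-\beta t}\Ec(0)\quad\text{for all }0\le t<T.
\end{equation}

(c) Suppose that $\Ac$ has an eigenvalue with $\Real\zeta>0$. Then there are $\sigma^0,V^0\in C_c^\infty(\Oc)$, $w^0,w^1\in C_c^\infty(\Omega)$ and $\varepsilon_*,C>0$ with the following property. For all small $\delta>0$, no weak solution with initial data
\begin{equation}\label{data}
[\rho,u,w,w_t](0)=[r+\delta\sigma^0+c_\delta,\ U+\delta V^0,\ \delta w^0,\ \delta w^1]
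\end{equation}
satisfies $\Ec\le\varepsilon_*$ throughout $[0,C|\log\delta|]$. Here $c_\delta=O(\delta^2)$ is the constant for which $\int\rho(0)=\int_\Oc r$.
\end{theorem}

\begin{corollary}\label{slow}
Let $r$ be constant. If $\|U\|_{C^3}$ is small enough, in terms of the geometry and $r,\nu,\lambda,\gamma$, then the conclusions of Theorem \ref{main}(b) hold.
\end{corollary}

\begin{remark}\rm
Both alternatives occur. Corollary \ref{slow} covers slow Poiseuille flow past a panel. For rigid walls, Kagei and Nishida \cite{KN} found eigenvalues with positive real part for plane Poiseuille flow at suitable Mach and Reynolds numbers. Part (c) turns these into nonlinear instability in the energy norm. As with any linearization principle, the case where the rightmost eigenvalue is purely imaginary remains undecided.
\end{remark}

\begin{remark}\rm
The theorem concerns every weak solution, and its proof uses no existence theory. For rigid smooth walls, global weak solutions with the strong energy inequality exist for all finite energy data \cite{FNP,NS}. For a moving plate and $\gamma>12/7$, weak solutions are constructed in \cite{BS,TW}, in geometries of the types \textsf{(G.2)} and \textsf{(G.1)}, up to the time of a contact. There the energy inequality is recorded only from time $0$, which is why we separate (\ref{stab}) from (\ref{decay}). The bound $|w|\le a/2$ excludes contact. Like these works, and unlike \cite{AG}, we use no-slip boundary conditions.
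\end{remark}

\subsection{Literature}

The linearized flow-plate system with $U=0$ was studied by Chueshov \cite{Ch}, and the dissipative model with $U\ne0$ in \cite{AG}. A non-dissipative interface condition was introduced in \cite{AGW}, and its long time behavior was studied in \cite{G1,G2} under restrictions on $U$. All these works concern a linear flow equation on a fixed domain. For the nonlinear problem, Maity and Takahashi \cite{MT} obtained global strong solutions near rest when the plate is damped, and Trifunovi\'c \cite{Tr} proved weak-strong uniqueness.

For incompressible flow the linearization principle is classical; see \cite{Sa,Yu,FPS}. For compressible flow in domains with walls, the multidimensional stability theorems known to us concern rest states, small flows, or particular flows in restricted parameter ranges, and are set in spaces of smooth functions; see e.g.\ \cite{MN,Va,Ka,LZ}. Spectral stability is known to imply nonlinear stability for steady flows on an interval \cite{MZ}, and, under further hypotheses, for planar shocks \cite{Zu}. For weak solutions, exponential convergence to a \emph{rest} state was proved in \cite{FZZ,PS}, and with large potential forces in \cite{KPX,SX}. We know of no linearization principle for general steady compressible flows in three dimensions, with or without a plate.

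There are two obstacles. First, the continuity equation loses a derivative, so that Duhamel's formula does not close. In $H^k$ one usually avoids this by energy estimates in which $\nabla U$ is small compared with the damping of the density. Second, the energy of a perturbation satisfies an inequality containing $\int H\dv U$. This term has no sign, is not small, and is not compact.

Our main observation is that a second convex functional of the density, modelled on $\rho\log(\rho/r)$, has essentially no such term, because $\dv(rU)=0$. The effective viscous flux shows that this functional is dissipated in the interior, up to compact terms. It may therefore be added to the energy with an arbitrarily large coefficient. Near the boundary $\dv U$ is small, and a Bogovskii multiplier suffices. This yields Proposition \ref{garding}. A compactness argument then replaces Duhamel's formula.

Several tools are borrowed. The relative energy is that of \cite{FJN,Tr}. The effective viscous flux and the truncations $T_K,L_K$ come from \cite{Ho,Li,FNP}. Lyapunov functionals containing the Bogovskii operator appear in \cite{FZZ,PS,KPX}, and the multiplier in Corollary \ref{slow} is a variant of that in \cite{Ch}. The Piola transform is used as in \cite{LR}. Estimates modulo compact seminorms are a standard device in the theory of plates \cite{CL}.

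\section{Some Supporting Results}

In Sections \ref{s41}--\ref{s45} we consider a weak solution on a time interval where $\Ec\le\varepsilon_0$, with $\varepsilon_0$ small. Time derivatives are distributional, and differentiated functionals are identified with their absolutely continuous representatives. Put $s_*=4$, or $s_*=6$ in class \textsf{(G.0)}. By (\ref{gamma}) we may fix $\gamma_0<\min\{\gamma,2\}$ and $s_0<s_*$ with
\begin{equation}\label{exps}
\frac1{\gamma_0}+\frac16+\frac1{s_0}<1 .
\end{equation}

\subsection{The Ambient Flow on the Moving Domain}\label{s41}

Let $F=\nabla\Psi$, $J=\det F=1+\partial_3Z$, $W=1+|\nabla Z|$ and $Y=|Z_t|+d|\nabla Z_t|$. By (\ref{Z}),
\[
\tfrac12\le J\le\tfrac32,\qquad |F|+|F^{-1}|\lesssim W,\qquad \|W\|_s\lesssim1\ \ (s<\infty),\qquad \|Y\|_s\lesssim\|w_t\|_s .
\]
Thus a factor $W$ costs only an arbitrarily small loss in a Lebesgue exponent. In particular, if $\phi\in H^1(\Oc_w)$ vanishes on $S$, then $\|\phi\circ\Psi\|_{W^{1,s}(\Oc)}\lesssim\|\nabla\phi\|_2$ for $s<2$. So $\|\nabla\phi\|_2$ controls $\|\phi\|_s$ for $s<6$, and the $L^s$ norm of the trace for $s<4$. Pulling back also justifies the divergence theorem on $\Oc_w$, and the transport formula $\ddt\int\vartheta=\int\dv(\vartheta u)$ for $\vartheta\in C^1(\Xb)$.

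For a vector field $b$ on $\Oc$, define the Piola transform by $(\Pc b)\circ\Psi=J^{-1}Fb$. Put $[b]=|\nabla b|+|b|/\dist(x,\partial\Oc)$. Hardy's inequality gives $\|[b]\|_s\lesssim\|\nabla b\|_s$ for $b\in W^{1,s}_0(\Oc)$, $1<s<\infty$. The Piola identity, the chain rule and the bound $d|\nabla^2Z|\lesssim1$ give
\begin{equation}\label{piola}
\begin{array}{c}
(\dv\Pc b)\circ\Psi=J^{-1}\dv b,\qquad |\nabla\Pc b|\circ\Psi\lesssim W^2[b],\\[3pt]
|\partial_t\Pc b|\circ\Psi\lesssim W(|b_t|+Y[b]).
\end{array}
\end{equation}
We adapt the ambient field to $\Oc_w$ by setting $\Ut=r^{-1}\Pc m$, where $m=rU$. It vanishes on $\partial\Oc_w$, and $\dv(r\Ut)=0$. Moreover
\begin{equation}\label{Udiff}
(\Pc m-m)\circ\Psi=J^{-1}\big[(m\cdot\nabla Z)\ez-m\,\partial_3Z\big]+m-m\circ\Psi .
\end{equation}
The right side is $O(|Z|+d|\nabla Z|)$, and its gradient is $O(|Z|+|\nabla Z|+d|\nabla^2Z|)$. Hence, for $s<\infty$,
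\begin{equation}\label{Ut}
\begin{array}{c}
\|\Ut-U\|_\infty\lesssim\|w\|_\infty,\qquad \|\nabla(\Ut-U)\|_s\lesssim\|w\|_{W^{1,2s}},\qquad |\Ut_t|\circ\Psi\lesssim WY,\\[3pt]
|\dv\Ut|=|\Ut\cdot\nabla\log r|\lesssim|U|+\|w\|_\infty .
\end{array}
\end{equation}
For the nonlinear problem we put $v=u-\Ut$. This field equals $w_t\ez$ on the plate and vanishes on $S$. Let $\ee$ be the functional (\ref{dist}) with $v$ in place of $u-U$, and let
\[
D=\|\nabla v\|_2^2,\qquad N=(\ee+D)^{1/2}.
\]
Then $\ee$ is comparable to $\Ec$, and $\ee+\df$ is continuous. Also $\|v\|_s\lesssim\sqrt D$ for $s<6$, and $\|w_t\|_s\lesssim\sqrt D$ for $s<4$.

\begin{lemma}\label{test}
Call a function \emph{regular} if it lies in $L^\infty_tW^{1,s}_x$ for all $s<\infty$, and its time derivative lies in $L^2_tL^s_x$ for all $s<s_*$. Regular functions on $\Xb$ are test functions for (W.ii). The following pairs $[\phi,\psi]$ are test functions for (W.iii):

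(a) $[\Pc b,0]$, where $b$ is regular on $\Oc$, vanishes on $\partial\Oc$, and has bounded divergence;

(b) $[\Ut,0]$ and $[w_\ext,w]$;

(c) $[\phi,0]$, where $\phi$ is regular, is compactly supported in the fluid domain, and has bounded divergence.
\end{lemma}

\pf By (\ref{exps}), $\rho u\in L^2_tL^{s_0'}_x$, and $\rho|u|^2\in L^1_tL^s_x$ for some $s>1$. Also $p(\rho)\in L^1$. Hence all terms pass to the limit under mollification. This proves the first assertion and (c).

For (a), take a smooth vector field which is transversal to the Lipschitz boundary $\partial\Oc$ and points inward. Its flow maps $\overline\Oc$ into $\Oc$. Extend $b$ by zero, apply the Piola transform of this flow for a short time, and mollify in $x$. We get compactly supported fields $b_n$, with uniformly bounded divergence, such that $b_n\to b$ in $W^{1,s}$ boundedly in $t$, and $\partial_tb_n\to b_t$ in $L^2_tL^s_x$ for $s<s_*$. Part (c) applies to $\Pc b_n$, and (\ref{piola}) permits the passage to the limit.

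Next, $\Ut=\Pc b$ with $b=m/(r\circ\Psi)$, and $|\dv b|\lesssim1$ by (\ref{Z}). So (a) applies. Finally, approximate $w$ by shifting its support into $\Omega$ with an inward flow and mollifying. The approximations converge in $L^2_tH^2$ and uniformly, and their time derivatives converge in $L^2_tL^s$ for $s<4$. \qed

\subsection{Lower Order Terms}

For $K\ge\max\{1,2\sup r\}$, let $T_K$ be smooth and concave, with $T_K(z)=z$ for $z\le K$, and constant for $z\ge2K$. Decompose
\[
\rho=r+q+\rho_\sharp,\qquad q=T_K(\rho)-r,\qquad \rho_\sharp=\rho-T_K(\rho)\ge0 .
\]
The function $H$ is comparable to $(\rho-r)^2$ for $\rho\le2\sup r$, and to $\rho^\gamma$ otherwise. Hence $q(p(\rho)-p(r))\ge c_0H$ and $\rho_\sharp\le CK^{1-\gamma}H$, with constants independent of $K$. We fix $K$ so large that
\begin{equation}\label{K}
q(p(\rho)-p(r))\ge c_0H,\qquad \mu\rho_\sharp|\dv\Ut|\le\tfrac12c_0H .
\end{equation}
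Put $\epsilon=\ee^{1/\gamma_0-1/2}$, which tends to zero with $\ee$. Then $p(\rho)-p(r)=p'(r)q+O(H)$, and
\[
\|q\|_s\lesssim\ee^{1/s}\ \ (2\le s\le\infty),\qquad \|\rho_\sharp\|_1+|\{\rho>K\}|\lesssim\ee,\qquad \|\rho_\sharp\|_{\gamma_0}\lesssim\epsilon\sqrt\ee .
\]
By (W.ii), the transport formula and $\dv(r\Ut)=0$, the zero extension of $q$ solves
\begin{equation}\label{q}
q_t+\dv(qu)=Q\equiv-(\rho T_K'(\rho)-T_K(\rho))\dv u-\dv(rv),\qquad \|Q\|_2\lesssim N .
\end{equation}

To the weak solution we attach the state
\[
y=[\hat q,\hat v,w,w_t]\in\Ht,\qquad \hat q=J\,q\circ\Psi,\qquad \hat v=v\circ\Psi .
\]
Since $|\{\rho<r/2\}|\lesssim\ee$ and $\|v\|_4\lesssim\sqrt D$, we have
\begin{equation}\label{y}
\|y\|^2\le C_*N^2,\qquad |y|_-^2\lesssim\ee+\ee^{1/2}D .
\end{equation}
Call a quantity \emph{weak} if, for every $\kappa>0$, it is bounded by $\kappa N+C_\kappa|y|_-$ whenever $\ee\le\varepsilon_\kappa$. Call it \emph{negligible}, and denote it by $\Rc$, if in the same sense it is bounded by $\kappa N^2+C_\kappa|y|_-^2$. A weak quantity times $O(N)$ is negligible.

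By Lemma \ref{ehrling} of the Appendix, the following are weak:
\[
\|v\|_3,\qquad \|w_t\|_2,\qquad \|w\|_{W^{1,s}}\ (s<\infty),\qquad \|w\|_\infty,\qquad \|\mathcal{K}\hat q\|,
\]
where $\mathcal K$ is any compact operator defined on $L^2(\Oc)$. For $w_t$ we use the compactness of the trace map $W^{1,5/3}(\Oc)\to L^2(\Gamma)$. The quantity $\epsilon N$ is weak as well.

Split $\rho=T_K(\rho)+\rho_\sharp$ and use (\ref{exps}). This gives, for any field $X$,
\[
\int\rho|v||X|\lesssim\|v\|_3\|X\|_{3/2}+\epsilon\sqrt{\ee D}\,\|X\|_{s_0}.
\]
Therefore
\begin{equation}\label{rule}
\|X\|_{3/2}\lesssim N\ \text{ and }\ \|X\|_{s_0}\lesssim1+\sqrt D\qquad\Longrightarrow\qquad\int\rho v\cdot X=\Rc .
\end{equation}
In particular $\int\rho|v|^2=\Rc$. Similarly $\int|\rho-r||v|=\Rc$.

\subsection{The Equation for the Perturbation and a Basic Energy Relation}

The function $R=f+G-U\cdot\nabla U$ is Lipschitz and vanishes on $\Oc$. Hence $|R|\lesssim\|w\|_\infty$ on $\Oc_w$. Put
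\[
X_0=\Ut_t+v\cdot\nabla\Ut+\Ut\cdot\nabla\Ut-U\cdot\nabla U-R,
\]
\[
\Fc(\phi,\psi)=-\int\big[\rho X_0+(\rho-r)G\big]\cdot\phi-\int\Sb(\nabla(\Ut-U)):\nabla\phi+\int_\Omega k(w)\psi .
\]
By (\ref{Ut}), $\|X_0\|_{s_0}\lesssim N$. Also $\|k(w)\|_2\lesssim\|w\|_{H^1}$. So, if $\phi$ vanishes on $S$,
\[
|\Fc(\phi,\psi)|\lesssim N\big(\|\phi\|_2+\epsilon\|\nabla\phi\|_2\big)+\|w\|_{W^{1,4}}\big(\|\nabla\phi\|_2+\|\psi\|_2\big).
\]
Thus
\begin{equation}\label{rule2}
\|\phi\|_2\text{ weak and }\|\nabla\phi\|_2+\|\psi\|_2\lesssim N\qquad\Longrightarrow\qquad\Fc(\phi,\psi)=\Rc .
\end{equation}

\begin{proposition}\label{basic}
Let $M(\phi,\psi)=\int\rho v\cdot\phi+\int_\Omega w_t\psi$. For the test functions of (W.iii) and of Lemma \ref{test},
\begin{equation}\label{M}
\begin{split}
\ddt M(\phi,\psi)&+\int\Sb(\nabla v):\nabla\phi-\int(p(\rho)-p(r))\dv\phi+\int_\Omega\Delta w\Delta\psi\\
&=\int\rho v\cdot(\phi_t+u\cdot\nabla\phi)+\int_\Omega w_t\psi_t+\Fc(\phi,\psi).
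\end{split}
\end{equation}
Moreover, after any starting time,
\begin{equation}\label{energy}
(\ee+\df)'+\nu D\le C_1\int|U|H+\Rc .
\end{equation}
\end{proposition}

\pf If $\phi\in H^1(\Oc_w)$ equals $\psi\ez$ on the plate and vanishes on $S$, the divergence theorem gives
\begin{equation}\label{green}
-\int\Sigma:\nabla\phi+\int_\Omega g\psi=\int rG\cdot\phi+\int_\Omega k(w)\psi .
\end{equation}
We also have the algebraic identity
\begin{equation}\label{alg}
\rho f+rG-\rho(\Ut_t+u\cdot\nabla\Ut)=-\rho X_0-(\rho-r)G .
\end{equation}
Subtract from (W.iii) the continuity equation tested with $\Ut\cdot\phi$. Then (\ref{green}) and (\ref{alg}) give (\ref{M}).

For the energy, write
\[
\ee=E-\int\rho u\cdot\Ut+\int\rho\Big(\frac12|\Ut|^2-P'(r)\Big)+\int p(r)+\frac12\|w\|_2^2 .
\]
Use (W.iv) for the first term, (W.iii) with $[\Ut,0]$ for the second, the continuity equation for the third, and the transport formula for the fourth. This yields
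\begin{align*}
(\ee+\df)'={}&-\int\Sb(\nabla u):\nabla v+\int\rho(f-\Ut_t-u\cdot\nabla\Ut)\cdot v+\int_\Omega(g+w)w_t\\
&-\int p(\rho)\dv\Ut+\int p(r)\dv u-\int(\rho-r)\,u\cdot\nabla P'(r).
\end{align*}
Since $\Ut\cdot\nabla P'(r)=-p'(r)\dv\Ut$, the second line equals
\[
-(\gamma-1)\int H\dv\Ut+\int p(r)\dv v-\int(\rho-r)\,v\cdot\nabla P'(r).
\]
Now apply (\ref{green}) with $[\phi,\psi]=[v,w_t]$, and (\ref{alg}):
\begin{align*}
(\ee+\df)'+\int\Sb(\nabla v):\nabla v={}&-(\gamma-1)\int H\dv\Ut+\Fc(v,w_t)\\
&-\int(\rho-r)\,v\cdot\nabla P'(r)+\int_\Omega ww_t .
\end{align*}
The last three terms are negligible, and (\ref{Ut}) gives (\ref{energy}). \qed

\subsection{Recovering the Energy and the Interior Damping}

\begin{lemma}\label{recover}
There is a functional $M_*$ such that $|M_*|\le C_2\ee$ and
\begin{equation}\label{BP}
M_*'+\ee\le C_2D+\Rc .
\end{equation}
\end{lemma}

\pf \textbf{Step 1 (the plate).} Take $[\phi,\psi]=[w_\ext,w]$ in (\ref{M}). The norms $\|\phi\|_{H^1}$ and $\|\dv\phi\|_\infty$ are weak, and $\|p(\rho)-p(r)\|_1\lesssim\sqrt\ee$. Also $\|\phi_t+u\cdot\nabla\phi\|_{s_0}\lesssim N$, and $\|w_t\|_2^2=\Rc$. By (\ref{rule}) and (\ref{rule2}), the functional $M_1=M(w_\ext,w)$ satisfies
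\begin{equation}\label{plate}
M_1'+\|\Delta w\|_2^2=\Rc,\qquad |M_1|\lesssim\ee .
\end{equation}

\textbf{Step 2 (the density).} Let $\Bo$ be the operator of Theorem \ref{bog}. Put $b=\Bo(\hat q-\langle\hat q\rangle)$ and $\phi=\Pc b$. Then $\|[b]\|_s\lesssim\|q\|_s$ for $1<s<\infty$, and
\[
\dv\phi=q-\langle\hat q\rangle/(J\circ\Psi^{-1}).
\]
The quantities $|\langle\hat q\rangle|$ and $\|\phi\|_2\lesssim\|b\|_3$ are weak, because they come from compact operators applied to $\hat q$. Since $\|W^2-1\|_4\lesssim\sqrt\ee$, (\ref{piola}) gives
\[
\|\nabla\phi\|_2\lesssim\|[b]\|_2+\|W^2-1\|_4\|[b]\|_4\lesssim\sqrt\ee .
\]
It is here that the boundedness of $q$ compensates for the lack of Lipschitz regularity of $\Oc_w$.

To estimate $b_t$, test (\ref{q}) with $\vartheta\circ\Psi^{-1}$, where $\vartheta\in C_c^\infty(\Xb)$:
\[
\ddt\int_\Oc\hat q\vartheta=\int_\Oc\big(A\cdot\nabla\vartheta+J(Q\circ\Psi)\vartheta\big),\qquad A=\hat q\,F^{-1}(u\circ\Psi-Z_t\ez).
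\]
By Theorem \ref{bog}, $\|b_t\|_s\lesssim\|A\|_s+\|Q\|_2$ for $1<s\le6$. Now $|A|\lesssim W|\hat q|(1+|\hat v|+Y)$. Hence $\|b_t\|_s\lesssim N$ for $s<2$, and $\|b_t\|_s\lesssim1+\sqrt D$ for $s<s_*$. In particular, Lemma \ref{test}(a) applies. By (\ref{piola}),
\[
|\phi_t+u\cdot\nabla\phi|\circ\Psi\lesssim W|b_t|+W^2(1+|\hat v|+Y)[b],
\]
so $X=\phi_t+u\cdot\nabla\phi$ satisfies the hypotheses of (\ref{rule}). With $M_2=M(\phi,0)$, relations (\ref{M}), (\ref{K}) and (\ref{rule2}) give
\begin{equation}\label{dens}
-M_2'+c_0\int H\le C\sqrt{\ee D}+\Rc .
\end{equation}
Since $2\gamma_0'<6$, we have $\int\rho|\phi|^2\lesssim\|\nabla\phi\|_2^2\lesssim\ee$. Thus $|M_2|\lesssim\ee$.

\textbf{Step 3.} We have $\ee=\int H+\frac12\|\Delta w\|_2^2+\Rc$. So (\ref{plate}), (\ref{dens}) and Young's inequality give (\ref{BP}) with $M_*=M_1-2M_2/c_0$. \qed

The right side of (\ref{BP}) contains $D$, so only a small multiple of (\ref{BP}) can be added to (\ref{energy}). The next inequality does not contain $D$, and may be multiplied by any constant.

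\begin{lemma}\label{interior}
There is a constant $C_3$ with the following property. For every $\chi\in C_c^\infty(\Oc)$ with $0\le\chi\le1$, and every $\omega\ge1$, there is a functional $I$ such that, for $\ee$ small,
\begin{equation}\label{I}
I'+\frac{c_0}2\int\chi H\le C_3\int|U||\nabla\chi|H+\Rc,\qquad -\frac{C_3}\omega\,\ee\le I\le C_3\ee .
\end{equation}
The constants in $\Rc$ depend on $\chi$ and $\omega$.
\end{lemma}

\pf \textbf{Step 1 (an entropy).} Let $L_K(z)=z\int_1^zT_K(\tau)\tau^{-2}d\tau$. This function is convex, equals $z\log z$ for $z\le K$, is affine for large $z$, and satisfies $zL_K'-L_K=T_K$. By approximation near $z=0$, it may be used in (W.ii). Put
\[
L=L_K(\rho)-L_K(r)-L_K'(r)(\rho-r)=L_K(\rho)-\rho(\log r+1)+r .
\]
Then $0\le L\lesssim\min\{H,|\rho-r|\}$. In the fluid domain,
\begin{align*}
L_t+\dv(Lu)&=-q\dv u-(\rho-r)\,u\cdot\nabla\log r\\
&=-q\dv v-(\rho-r)\,v\cdot\nabla\log r+\rho_\sharp\dv\Ut .
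\end{align*}
The second equality uses $\Ut\cdot\nabla\log r=-\dv\Ut$, and is the cancellation on which the proof depends. For $\ee$ small, $\chi$ is supported in $\Oc_w$. Therefore
\begin{equation}\label{entropy}
\ddt\int\chi L=-\int\chi q\dv v+\int L\,U\cdot\nabla\chi+\int\chi\rho_\sharp\dv\Ut+\Rc .
\end{equation}

\textbf{Step 2 (the effective viscous flux).} Take $\chi_1\in C_c^\infty(\Oc)$, with $0\le\chi_1\le1$, equal to $1$ on the support of $\chi$. Put
\[
\Phi=(\Delta-\omega^2)^{-1}(\chi q)\ \text{ on }\Xb,\qquad \phi=\chi_1\nabla\Phi .
\]
Then
\[
\dv\phi=\chi q+\omega^2\chi_1\Phi+\nabla\chi_1\cdot\nabla\Phi,\qquad \curl\phi=\nabla\chi_1\times\nabla\Phi .
\]
Since $\Psi$ is uniformly Lipschitz on compact subsets of $\Oc$,
\[
\|\Phi\|_{H^1}\lesssim\|\chi q\|_{H^{-1}}\lesssim\|\hat q\|_{H^{-1}(\Oc)}\le|y|_- .
\]
Elliptic regularity gives $\|\nabla\phi\|_s\lesssim\|q\|_s$ for $1<s<\infty$, and $\|\Phi\|_{W^{1,\infty}}\lesssim\ee^{1/4}$. Because $\phi$ has compact support,
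\[
\int\Sb(\nabla v):\nabla\phi=\mu\int\dv v\dv\phi+\nu\int\curl v\cdot\curl\phi=\mu\int\chi q\dv v+\Rc .
\]
Using $p(\rho)-p(r)=p'(r)q+O(H)$, we also get
\[
\int(p(\rho)-p(r))\dv\phi=\int\chi q\,(p(\rho)-p(r))+\Rc .
\]
By (\ref{q}), $\|\phi_t\|_s\lesssim\|qu\|_s+\|Q\|_2$ for $1<s<6$. So Lemma \ref{test}(c), (\ref{rule}) and (\ref{rule2}) apply. With $M_3=M(\phi,0)$, relation (\ref{M}) becomes
\begin{equation}\label{flux}
M_3'=-\mu\int\chi q\dv v+\int\chi q\,(p(\rho)-p(r))+\Rc .
\end{equation}
The kernel of $\nabla(\Delta-\omega^2)^{-1}$ has $L^1$ norm at most $C/\omega$. Hence
\[
\int\rho|\phi|^2\lesssim\|\phi\|_2^2+\|\rho_\sharp\|_1\|\phi\|_\infty^2\lesssim\ee/\omega^2,
\]
and $|M_3|\le C\ee/\omega$, with constants independent of $\chi$ and $\omega$.

\textbf{Step 3.} Let $I=\mu\int\chi L-M_3$. The terms containing $\dv v$ in (\ref{entropy}) and (\ref{flux}) cancel, and (\ref{K}) gives (\ref{I}). \qed

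\subsection{An A Priori Estimate Modulo Compact Terms}\label{s45}

\begin{proposition}\label{garding}
There are $\varepsilon_0,C_0>0$ such that, if $t_0$ is a starting time and $\Ec\le\varepsilon_0$ on $[t_0,t]$, then
\begin{align}
(\ee+\df)(t)+\int_{t_0}^tN^2&\le C_0\ee(t_0)+C_0\int_{t_0}^t|y|_-^2,\label{G}\\
(\ee+\df)(t)+\int_{t_0}^tN^2&\le C_0e^{C_0(t-t_0)}\ee(t_0).\label{gron}
\end{align}
\end{proposition}

\pf Put $\alpha=\min\{1/4,\nu/2\}/C_2$ and $\alpha_1=2C_1\|U\|_\infty/c_0$, and consider
\[
\mathcal{L}=\ee+\df+\alpha M_*+\alpha_1I .
\]
By (\ref{energy}), (\ref{BP}) and (\ref{I}),
\[
\mathcal{L}'+\alpha\ee+\frac\nu2D\le\int\big[C_1(1-\chi)+\alpha_1C_3|\nabla\chi|\big]|U|\,H+\Rc .
\]
Recall that $|U|\lesssim\dist(x,\partial\Oc)$. For small $l>0$, let $\chi$ be a mollification of the function which, in $\Oc$, equals
\[
\min\Big\{1,\ \frac{\log^+(\dist(x,\partial\Oc)/l^2)}{\log(1/l)}\Big\}.
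\]
For $\|w\|_\infty\le l$, we have $(1-\chi)|U|\lesssim l$ and $|\nabla\chi||U|\lesssim1/\log(1/l)$ on $\Oc_w$. Fix $l$ so that the integral on the right is at most $\alpha\ee/2$. Next fix $\omega$ with $\alpha_1C_3/\omega\le1/4$. Finally choose $\kappa$, and then $\varepsilon_0$, so as to absorb $\Rc$. We obtain
\begin{equation}\label{lyap}
\mathcal{L}'+cN^2\le C|y|_-^2,\qquad \tfrac12(\ee+\df)\le\mathcal{L}\le C(\ee+\df).
\end{equation}
The bounds on $\mathcal{L}$ hold almost everywhere, and so everywhere by continuity. Integration gives (\ref{G}). Then (\ref{y}) and Gronwall's inequality give (\ref{gron}). \qed

\subsection{The Linearized Flow-Structure Semigroup}

\begin{proposition}\label{linear}
(a) $\Ac$ generates a $C_0$-semigroup on $\Hc$.

(b) Let $y\in L^2(0,T;\Hc)$ solve (\ref{linw}) in the sense of distributions. Suppose that $v\in L^2(0,T;H^1(\Oc))$, with boundary values $\xi\ez$ on $\Gamma$ and $0$ on $S$. Then $y=e^{\Ac t}y_0$ for some $y_0\in\Hc$.

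(c) The essential growth bound of $e^{\Ac t}$ is negative.
\end{proposition}

\pf In this proof $\ee=\frac12\|y\|^2$, $D=\|\nabla v\|_2^2$ and $N^2=\ee+D$. The field $U$ is Lipschitz and vanishes on $\partial\Oc$. So $\sigma\mapsto-\dv(\sigma U)$, with its maximal domain, generates a group on $L^2(\Oc)$. On that domain the commutator lemma \cite{DL} gives
\begin{equation}\label{comm}
-\int\varpi\sigma\dv(\sigma U)=\frac12\int\sigma^2(U\cdot\nabla\varpi-\varpi\dv U)\quad\text{for }\varpi\in C^1(\overline\Oc).
\end{equation}
Take $\varpi=p'(r)/r$ here, and $[\phi,\psi]=[v,\xi]$ in (\ref{linw}). Since $|\dv U|\lesssim|U|$, we find for $y\in D(\Ac)$
\begin{equation}\label{line}
\Big|(\Ac y,y)+\int\Sb(\nabla v):\nabla v\Big|\lesssim\int|U|\sigma^2+N\big(\|v\|_2+\|w\|_{H^1}\big).
\end{equation}

(a) By (\ref{line}), $(\Ac y,y)\le C\|y\|^2-\frac\nu2D$. To solve $(\zeta-\Ac)y=y^*$ for large real $\zeta$, eliminate
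\[
\sigma=(\zeta+\dv(\cdot\,U))^{-1}(\sigma^*-\dv(rv)),\qquad w=(\xi+w^*)/\zeta .
\]
What remains is a variational problem for $[v,\xi]\in\mathcal{V}$, with a bounded bilinear form. The computation leading to (\ref{line}) bounds the associated quadratic form from below by $(\zeta-C)\|y\|^2+\frac\nu2D$, where $y$ is built from $[v,\xi]$ with $y^*=0$. As $w=\xi/\zeta$ in that case, the form is coercive on $\mathcal{V}$. The Lax-Milgram theorem gives a solution. It lies in $\Hc$, because $\int\dv(\sigma U+rv)=\int_\Omega r\xi$. Now apply the Lumer-Phillips theorem; the density of the domain is automatic in a Hilbert space.

(b) Let $y^\varepsilon$ be a one-sided mollification of $y$ in time, defined on $[0,T-\varepsilon]$. Then $\xi^\varepsilon=w^\varepsilon_t\in H^2_0(\Omega)$. So $y^\varepsilon$ takes values in $D(\Ac)$, and $y^\varepsilon=e^{\Ac t}y^\varepsilon(0)$. By (\ref{line}), $\|y^\varepsilon\|^2$ is bounded in $W^{1,1}$, uniformly in $\varepsilon$. Let $y_0$ be a weak limit point of $y^\varepsilon(0)$.

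(c) Let $y=e^{\Ac t}y_0$ with $y_0\in D(\Ac)$. Put $H=p'(r)\sigma^2/(2r)$, and define $\Rc$ as before, but with no smallness condition. Then (\ref{line}) is (\ref{energy}) with $\df=0$. Taking $\varpi=\chi/r$ in (\ref{comm}) gives the counterpart of (\ref{entropy}):
\[
\ddt\int\frac{\chi\sigma^2}{2r}=-\int\chi\sigma\dv v+\int\frac{\sigma^2}{2r}\,U\cdot\nabla\chi+\Rc .
\]
Now use in (\ref{linw}) the three multipliers
\[
[w_\ext,w],\qquad [\Bo(\sigma-\langle\sigma\rangle),0],\qquad [\chi_1\nabla(\Delta-\omega^2)^{-1}(\chi\sigma),0].
\]
For each of them $\|\phi\|_2$ is weak and $\|\nabla\phi\|_2+\|\psi\|_2\lesssim\sqrt\ee$. Also $\|\phi_t\|_2\lesssim N$, since $\|\sigma_t\|_{(H^1)'}\lesssim N$. Consequently, with $M=\int rv\cdot\phi+\int_\Omega\xi\psi$,
\[
M'+\int\Sb(\nabla v):\nabla\phi-\int p'(r)\sigma\dv\phi+\int_\Omega\Delta w\Delta\psi=\Rc .
\]
This gives (\ref{plate}), (\ref{dens}) and (\ref{flux}), with $\sigma$ in place of $q$ and $p'(r)\sigma$ in place of $p(\rho)-p(r)$. The combination in Proposition \ref{garding} then yields (\ref{lyap}) with $\df=0$. By density, for all $y_0\in\Hc$,
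\[
\|e^{\Ac t}y_0\|^2\le Ce^{-ct}\|y_0\|^2+C\int_0^t|e^{\Ac\tau}y_0|_-^2\,d\tau .
\]
For bounded $y_0$, the function $v$ is bounded in $L^2(0,t;H^1)$, and $\sigma_t$, $(rv)_t$ are bounded in $L^2(0,t;H^{-1})$. By the Aubin-Lions lemma, the integral tends to zero along any weakly null sequence of data. Hence the essential norm of $e^{\Ac t}$ is at most $Ce^{-ct/2}$. \qed

\subsection{Small Weak Solutions Follow Linear Trajectories}

The energy inequality is not used in this subsection, so the results apply on any time interval.

\begin{lemma}\label{compact}
Let $[\rho_n,u_n,w_n]$ be weak solutions on $[0,T]$, of mass $\int_\Oc r$, with $\sup_t\Ec_n\to0$. Let $\delta_n>0$ satisfy $\int_0^TN_n^2\lesssim\delta_n^2$. Then, along a subsequence, $y_n/\delta_n$ converges weakly in $L^2(0,T;\Ht)$ to some $y=e^{\Ac t}y_0$. For every bounded finite rank operator $\Pi$ on $\Ht$,
\begin{equation}\label{strong}
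\int_0^T\big(|y_n/\delta_n-y|_-^2+\|\Pi(y_n/\delta_n-y)\|^2\big)\to0 .
\end{equation}
Moreover, let $\vartheta$ and $\phi-\psi_\ext$ lie in $C_c^\infty(\Oc)$, and $\psi\in C_c^\infty(\Omega)$. Then
\begin{equation}\label{funct}
\frac1{\delta_n}\int(\rho_n-r)\vartheta,\qquad \frac1{\delta_n}M_n(\phi,\psi),\qquad \frac1{\delta_n}\int_\Omega w_n\psi
\end{equation}
converge uniformly on $[0,T]$ to $\int\sigma\vartheta$, $\int rv\cdot\phi+\int_\Omega\xi\psi$ and $\int_\Omega w\psi$.
\end{lemma}

\pf By (\ref{y}) we may assume that $y_n/\delta_n$ has a weak limit $y=[\sigma,v,w,\xi]$. We may also assume that $\hat v_n/\delta_n\rightharpoonup v$ in $L^2(0,T;W^{1,5/3}(\Oc))$. So $v$ has the boundary values required in Proposition \ref{linear}(b), and $\xi=w_t$. Since $\Psi_n\to\mathrm{id}$ and $J_n\to1$ uniformly, $q_n/\delta_n$ and $v_n/\delta_n$ have the same weak limits $\sigma$ and $v$ on compact subsets of $\Oc$. Lower semicontinuity then gives $v\in L^2(0,T;H^1(\Oc))$.

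Any quantity which is $O(\sqrt{\ee_n}\,N_n)$ is $o(\delta_n)$ in $L^2(0,T)$. This applies to the $L^1$ norms of
\[
\rho_\sharp,\quad H,\quad (\rho-r)v,\quad (\rho-r)X_0,\quad \rho v\otimes(u-U),\quad (u-U)\cdot\nabla(\Ut-U),\quad k(w)-k'w,
\]
where we omit the index $n$. Discard these terms from (\ref{M}), taken with time independent test functions as in (\ref{funct}), and divide by $\delta_n$. The remaining fluid integrands are bounded in $L^2(0,T;L^2(\Oc_{w_n}))$. So thin boundary layers contribute uniformly little, and it suffices to identify their limits on compact subsets of $\Oc$.

On such subsets $R=0$, and Taylor expansion of (\ref{Udiff}) gives $\Ut_n-U=\Lambda w_n+O(\ee_n)$. Therefore $(\Ut_n-U)/\delta_n\rightharpoonup\Lambda w$, and the first derivatives converge weakly as well. With $V=v+\Lambda w$ we find
\[
X_{0,n}/\delta_n\rightharpoonup\Lambda\xi+U\cdot\nabla\Lambda w+V\cdot\nabla U .
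\]
Since $\int rv\cdot(U\cdot\nabla\phi)=-\int r(U\cdot\nabla v)\cdot\phi$, the limit of (\ref{M}) is the last equation in (\ref{linw}). It extends to all of $\mathcal{V}$ by density. The first equation in (\ref{linw}) is the limit of
\[
(\rho_n-r)_t+\dv\big((\rho_n-r)u_n+rv_n\big)=0 .
\]
The mass condition reads
\[
\int(\rho_n-r)+\int_\Omega r(x',h)\,w_n=O(\ee_n),
\]
so $y$ takes values in $\Hc$. By Proposition \ref{linear}(b), $y=e^{\Ac t}y_0$.

The same bounds show that the functions (\ref{funct}) are bounded in $H^1(0,T)$. Hence they converge uniformly. It follows that $\delta_n^{-1}\int_\Oc\hat q_n\vartheta$ and $\delta_n^{-1}\int_\Oc r\hat v_n\cdot\phi$ converge strongly in $L^2(0,T)$ for $\vartheta,\phi\in C_c^\infty(\Oc)$. The embeddings $L^2\subset H^{-1}$, $W^{1,5/3}\subset L^2$ and $H^2_0\subset L^2$ are compact, so the first term in (\ref{strong}) tends to zero. Using $M_n(\psi_\ext,\psi)$ for the last component, we now see that $(y_n/\delta_n,z)$ converges in $L^2(0,T)$ for a dense set of $z\in\Ht$, and hence for all $z$. This deals with the second term. \qed

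\begin{corollary}\label{shadow}
Given $\tau,\kappa>0$ and a bounded finite rank operator $\Pi$, there is $\varepsilon>0$ with the following property. Let $\mathcal{I},\mathcal{I}'$ be consecutive intervals of length $\tau$, on which a weak solution of mass $\int_\Oc r$ satisfies $\Ec\le\varepsilon$. Put $\mathsf{N}=\int_{\mathcal{I}\cup\mathcal{I}'}N^2$. Then there is a trajectory $z$ of the linear semigroup on $\mathcal{I}\cup\mathcal{I}'$ such that
\[
\int_{\mathcal{I}}\|z\|^2\le C_*\int_{\mathcal{I}}N^2+\kappa\mathsf{N},\qquad \int_{\mathcal{I}\cup\mathcal{I}'}\big(|y-z|_-^2+\|\Pi(y-z)\|^2\big)\le\kappa\mathsf{N}.
\]
\end{corollary}

\pf Otherwise there is a sequence of counterexamples with $\sup\Ec_n\to0$ and $\mathsf{N}_n>0$. Apply Lemma \ref{compact} with $\delta_n^2=\mathsf{N}_n$, and let $z_n$ be $\delta_n$ times the limit. By (\ref{y}), weak lower semicontinuity and (\ref{strong}), $z_n$ satisfies both inequalities for large $n$. This is a contradiction. \qed

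\section{The Proof of Theorem \ref{main}}

Part (a) follows from Proposition \ref{linear} and Theorem \ref{quasi} of the Appendix.

\medskip
\noindent\textbf{Case I (no eigenvalue with $\Real\zeta\ge0$).} The semigroup decays exponentially. For the trajectory $z$ of Corollary \ref{shadow}, we therefore have $\int_{\mathcal{I}'}|z|_-^2\le Ce^{-c\tau}\int_{\mathcal{I}}\|z\|^2$. Choose $\tau$ large, and then $\kappa$ small. We obtain $\varepsilon_1\le\varepsilon_0$ such that
\begin{equation}\label{window}
\int_{\mathcal{I}'}|y|_-^2\le\frac1{4C_0}\int_{\mathcal{I}\cup\mathcal{I}'}N^2\quad\text{whenever }\Ec\le\varepsilon_1\text{ on }\mathcal{I}\cup\mathcal{I}' .
\end{equation}

Let $t_0$ be a starting time, and suppose that $\Ec\le\varepsilon_1$ on $[t_0,t]$. Go backward from $t$ in steps of length $\tau$, and apply (\ref{window}) as long as both intervals lie in $[t_0,t]$. Each point is counted at most twice on the right. The part which is left over lies in $[t_0,t_0+2\tau]$, where (\ref{y}) and (\ref{gron}) apply. Thus
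\[
\int_{t_0}^t|y|_-^2\le C_\tau\ee(t_0)+\frac1{2C_0}\int_{t_0}^tN^2 .
\]
Inserting this in (\ref{G}) gives
\begin{equation}\label{final}
(\ee+\df)(t)+\int_{t_0}^tN^2\le C_4\ee(t_0).
\end{equation}

Take $t_0=0$. Then $\Ec+\df\le C\Ec(0)$ for as long as $\Ec\le\varepsilon_1$. Recall that $\Ec+\df$ is continuous and $\df\ge0$. So if $\Ec(0)$ is small enough, $\Ec+\df$ never reaches $\varepsilon_1$. Together with (\ref{Ut}), this proves (\ref{stab}) and the bound $|w|\le a/2$.

Suppose now that almost every time is a starting time. By (\ref{final}), each starting time $t_i$ with $t_i+2C_4<T$ is followed, within time $2C_4$, by a starting time $t_{i+1}$ with $\ee(t_{i+1})\le\ee(t_i)/2$. Moreover $\ee(t)\le C_4\ee(t_i)$ for all $t\ge t_i$. This proves (\ref{decay}).

\medskip
\noindent\textbf{Case II (an eigenvalue with $\Real\zeta>0$).} Let $\Pi$ be the spectral projection for all eigenvalues with positive real part, extended by zero to $\Hc^\perp$. It is real and has finite rank. By Theorem \ref{quasi}, there are $\beta>0$ and $M\ge1$ such that, for $z\in\Hc$ and $t\ge0$,
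\[
\|\Pi e^{\Ac t}z\|\ge M^{-1}e^{3\beta t}\|\Pi z\|,\qquad \|(1-\Pi)e^{\Ac t}z\|\le Me^{\beta t}\|z\| .
\]
By density, we can choose smooth compactly supported $\sigma^0,V^0,w^0,w^1$ such that
\[
y^0=[\sigma^0,V^0-\Lambda w^0,w^0,w^1]\in\Hc,\qquad \Pi y^0\ne0 .
\]
The data (\ref{data}) then satisfy $\ee(0)\lesssim\delta^2$.

Fix $\tau$, to be specified shortly. On $\mathcal{I}_i=[i\tau,(i+1)\tau]$ put
\[
n_i=\int_{\mathcal{I}_i}N^2,\qquad a_i=\int_{\mathcal{I}_i}\|\Pi y\|^2,\qquad b_i=\int_{\mathcal{I}_i}|y|_-^2 .
\]
Given $\kappa>0$, apply Corollary \ref{shadow} with a still smaller constant, depending on $\tau$ and $\kappa$. It provides $\varepsilon_*\le\varepsilon_0$ such that, as long as $\Ec\le\varepsilon_*$,
\begin{align*}
a_{i+1}&\ge\tfrac12M^{-2}e^{6\beta\tau}a_i-\kappa(n_i+n_{i+1}),\\
b_{i+1}&\le Ca_{i+1}+Ce^{2\beta\tau}n_i+\kappa(n_i+n_{i+1}).
\end{align*}
Here $C$ does not depend on $\tau$ or $\kappa$. Let $\mathsf{N}_k=\sum_{i\le k}n_i$ and $\mathsf{A}_k=\sum_{i\le k}a_i$. By (\ref{gron}), $b_0+n_0\le C_\tau\ee(0)$. Sum the second inequality and insert it in (\ref{G}). For $\kappa\le1/(4C_0)$ we get
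\begin{equation}\label{rec1}
\mathsf{N}_{k+1}\le C_\tau\ee(0)+C\mathsf{A}_{k+1}+\Theta\mathsf{N}_k,\qquad \Theta=Ce^{2\beta\tau}\ge1 .
\end{equation}
Now fix $\tau$ so large that $\frac12M^{-2}e^{6\beta\tau}\ge4\Theta$. Summing the first inequality gives
\begin{equation}\label{rec2}
\mathsf{A}_{k+1}\ge4\Theta\mathsf{A}_k-2\kappa\mathsf{N}_{k+1}.
\end{equation}

Next we bound $a_0$ from below. Consider any sequence of solutions with data (\ref{data}), with $\delta\to0$ and $\Ec\le\varepsilon_0$ on $[0,\tau]$. By (\ref{gron}), Lemma \ref{compact} applies with $\delta_n=\delta$. Evaluating (\ref{funct}) at $t=0$ shows that $y_0=y^0$. Hence
\[
\delta^{-2}a_0\to\int_0^\tau\|\Pi e^{\Ac t}y^0\|^2\,dt>0 .
\]
So for small $\delta$ we have $a_0\gtrsim\delta^2\gtrsim\ee(0)$. By (\ref{rec1}), there is then a constant $B$, independent of $\kappa$ and $\delta$, such that
\[
\mathsf{N}_0\le B\mathsf{A}_0,\qquad \mathsf{N}_{k+1}\le B\mathsf{A}_{k+1}+\Theta\mathsf{N}_k .
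\]
Fix $\kappa\le\min\{1/(4B),1/(4C_0)\}$. This determines $\varepsilon_*$.

Suppose that $\mathsf{N}_k\le2B\mathsf{A}_k$, as is true for $k=0$. Then (\ref{rec2}) gives
\[
\mathsf{A}_{k+1}\ge4\Theta\mathsf{A}_k-\tfrac12\mathsf{A}_{k+1}-\Theta\mathsf{A}_k,
\]
that is, $\mathsf{A}_{k+1}\ge2\Theta\mathsf{A}_k$. In turn,
\[
\mathsf{N}_{k+1}\le B\mathsf{A}_{k+1}+2B\Theta\mathsf{A}_k\le2B\mathsf{A}_{k+1}.
\]
By induction, $\mathsf{A}_k\gtrsim2^k\delta^2$ whenever $\Ec\le\varepsilon_*$ on $[0,(k+1)\tau]$. On the other hand, (\ref{y}) and (\ref{G}) give
\[
\mathsf{A}_k\lesssim\mathsf{N}_k\lesssim\ee(0)+\int_0^{(k+1)\tau}\ee\lesssim1+k .
\]
Hence $k\lesssim|\log\delta|$. This proves (c), and completes the proof of Theorem \ref{main}. \qed

\noindent\textbf{Proof of Corollary \ref{slow}:} Let $\|U\|_{C^3}\le\varepsilon$, with $r$ constant. Then $\dv U=0$, and $\Lambda$, $G$, $k'$ are $O(\varepsilon)$. For a classical solution of (\ref{linw}), put $\ee_1=\frac12(\|y\|^2-\|w\|_2^2)$ and $D=\|\nabla v\|_2^2$. On $\Hc$ we have $|\int_\Omega w|\lesssim\|\sigma\|_2$, so $\ee_1$ is comparable to $\|y\|^2$. The energy identity gives
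\[
\ee_1'+\nu D\le C\varepsilon(\ee_1+D).
\]
By the mass constraint, $\sigma/r+\dv w_\ext$ has mean zero. We may therefore use the multiplier
\[
\phi=w_\ext-\Bo(\sigma/r+\dv w_\ext),\qquad \psi=w .
\]
It satisfies $\dv\phi=-\sigma/r$, $\|\phi\|_{H^1}\lesssim\sqrt{\ee_1}$ and $\|\phi_t\|_2\lesssim\sqrt{\ee_1}+\sqrt D$. For small $\varepsilon$, the functional $M=\int rv\cdot\phi+\int_\Omega\xi w$ therefore obeys $|M|\lesssim\ee_1$ and $M'+\ee_1\le CD$. Fix $\alpha>0$ small, and then take $\varepsilon$ much smaller than $\alpha$. Then $\ee_1+\alpha M$ is comparable to $\ee_1$ and decays exponentially. So $\Ac$ has no eigenvalue with $\Real\zeta\ge0$. \qed

\section{Appendix}

We state here the three standard results which were used above.

\begin{theorem}\label{bog}
(See \cite{GHH} and \cite[Theorem 10.11]{FN}.) On a bounded Lipschitz domain $\Oc$ there is a linear operator $\Bo$, defined on functions of mean zero, such that for $1<s<\infty$ and $k\in L^s(\Oc)$ of mean zero,
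\[
\dv\Bo k=k,\qquad \Bo k\in W^{1,s}_0(\Oc)^3,
\]
\[
\|\Bo k\|_{W^{1,s}}\le C_s\|k\|_s,\qquad \|\Bo k\|_s\le C_s\|k\|_{(W^{1,s'}(\Oc))'} .
\]
\end{theorem}

For periodic domains this follows from the Euclidean statement by the usual partition of unity, with smooth corrections of the means.

\begin{theorem}\label{quasi}
(See \cite[Corollary IV.2.11 and Theorem V.3.1]{EN}.) Let $A$ generate a $C_0$-semigroup whose essential growth bound is less than $-c$. Then the spectrum of $A$ in $\{\Real\zeta\ge-c\}$ consists of finitely many eigenvalues, and the corresponding spectral projection has finite rank. On the kernel of this projection the semigroup is $O(e^{-ct})$.
\end{theorem}

\begin{lemma}\label{ehrling}
(Ehrling's lemma.) Let $\mathcal{K}$ be a compact operator defined on a reflexive Banach space, and let $|\cdot|$ be a continuous norm on that space. Then for each $\kappa>0$ there is $C_\kappa$ such that $\|\mathcal{K}z\|\le\kappa\|z\|+C_\kappa|z|$ for all $z$.
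\end{lemma}

\end{document}
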